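\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\smallskip\noindent$\bullet~$\textsc{Step #1. }\textit{#2. }}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1. }}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}

\title{\textbf{Regularity and size of the singular set\\ for weak solutions to the\\ fractional mean curvature flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider weak solutions to the fractional mean curvature flow of order $s\in(0,1)$ in $\R^n$, $n\ge2$, continued past their singularities.

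We begin with an $\eps$-regularity theorem that plays the role of Brakke's theorem. It requires flatness from one side only, and only in measure, which would not suffice for $s=1$. It implies that the regular part of every weak solution is open and dense.

Next we prove that the gradient of a Lipschitz level set function vanishes, at a universal rate $r^\gamma$, at each singular point of each level set. Hence almost every level set is, at almost every time, a smooth hypersurface outside a closed set of dimension at most $n-1-\gamma$. The same is true for the flow of every smooth, strictly mean convex set.

No monotonicity formula is used. The main tool is the contact point argument by which Bonforte, Figalli and Ros-Oton proved positivity for the fractional porous medium equation.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The purpose of this paper is to develop a partial regularity theory for sets $E(t)\subset\R^n$, $n\ge2$, that move by
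\begin{equation}\label{flow}
V=-H(x,E(t))\qquad\mbox{on }\partial E(t).
\end{equation}
Here $V$ is the outer normal velocity and $H$ is the \textsl{fractional mean curvature} of order $s\in(0,1)$,
\[
H(x,E)={\rm PV}\int_{\R^n}(\chi_{E^c}-\chi_E)(y)\,K(y-x)\,dy,\qquad K(y)=|y|^{-n-s}.
\]
This is the gradient flow of the fractional perimeter of \cite{CRS}. It arises in dislocation dynamics and as a limit of threshold schemes with long range diffusion \cite{Imb,CSou}. Smooth solutions exist for a short time \cite{JL,AFW,MW}, but they may pinch off \cite{CSV}. They are continued by means of the level set equation
\begin{equation}\label{levelset}
u_t+|\nabla u|\,H\big(x,\{u(\cdot,t)\ge u(x,t)\}\big)=0,
\end{equation}
which has a unique global viscosity solution \cite{Imb,CMP}. Its level sets may fatten \cite{CDNV}. We ask how regular they are.

For the classical flow ($s=1$) there are well known answers. Brakke's theorem \cite{Bra,KT}, together with the work of Evans--Spruck \cite{ES} and Ilmanen \cite{Ilm}, shows that almost every level set is smooth $\mathcal H^{n-1}$-almost everywhere at almost every time. For mean convex sets, White \cite{Wh} bounded the dimension of the singular set, and Colding and Minicozzi \cite{CM} studied the arrival time at singular points.

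For $s<1$ the results that we know of concern stationary solutions, or sets that are close to graphs. Flat nonlocal minimal surfaces are smooth, by Caffarelli, Roquejoffre and Savin \cite{CRS} and Barrios, Figalli and Valdinoci \cite{BFV}. Cameron \cite{Cam} proved that a set at finite distance from a Lipschitz subgraph eventually becomes a Lipschitz subgraph. Cesaroni and Novaga obtained $C^{1,\alpha}$ estimates for entire Lipschitz graphs \cite{CN1} and studied the preservation of mean convexity \cite{CN2}. As they point out in \cite{CN1}, the analysis of singularities is held back by the lack of an analogue of Huisken's monotonicity formula. To our knowledge, neither an $\eps$-regularity theorem nor any bound on the singular set was available for weak solutions of \eqref{flow}. We prove both.

\noindent\textit{Contact points and mass. }Bonforte, Figalli and Ros-Oton \cite{BFR} compare a solution of $u_t+(-\Delta)^su^m=0$ with a barrier that grows in time. At a first contact point, the nonlocal operator controls the integral of the gap between the two. The equation bounds the operator, so contact is impossible when the gap has enough mass. We use this idea twice, the gap now being a set. Comparing the flow with a slightly bent hyperplane gives a weak Harnack inequality. Comparing one level set with a deformed copy of a nearby one shows that the two move apart unless they are nearly flat.

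\noindent\textit{Other ingredients. }Related uses of nonlocality appear in \cite{CRS,Cam,CC}, and barriers driven by a time integral of the mass appear in \cite{Sil}. Our improvement of flatness follows the scheme of \cite{Sav,CRS}. The deformation in Section \ref{sec.sing} is modeled on Caffarelli's sup-convolutions of variable radius \cite{Caf}, and its role is similar to that of Ilmanen's localized avoidance principle, see \cite{CCMS}. The alternative between decay of the gradient and flatness is familiar from $p$-Laplace equations; see \cite{GJS} for the fractional case. Passing from fast separation of level sets to generic regularity is an idea that we take from \cite{FRS,CMS}.

\noindent\textbf{Plan of the paper. }The results are stated in the next two subsections. Section \ref{sec.harnack} contains a density estimate and the weak Harnack inequality. Section \ref{sec.reg} is devoted to $\eps$-regularity and Section \ref{sec.sing} to the singular set. Section \ref{sec.comments} discusses the scope of the results. Appendix I relates our definitions to viscosity solutions, and Appendix II proves higher regularity.

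\subsection{Main results on regularity.}

We write $X=(x,t)$, $x=(x',x_n)$, and
\[
\|X\|=\max\{|x|,|t|^{\frac1{1+s}}\},\qquad Q_r(X_0)=B_r(x_0)\times(t_0-r^{1+s},t_0].
\]
The time slices of a space-time set $F$ are denoted by $F(t)$. Suppose that a set $A\subset\R^n$ is touched from outside by a ball at $x$, and let $\Pi$ be the tangent half-space that does not contain the ball. Then
\begin{equation}\label{H}
H(x,A)=2\int(\chi_\Pi-\chi_A)(y)\,K(y-x)\,dy\in(-\infty,+\infty].
\end{equation}

\begin{defn}\label{def}
Let $I$ be an interval. A relatively closed set $F\subset\R^n\times I$ is a {\sl subsolution} in $Q\subset\R^n\times I$ if
\begin{equation}\label{sub}
\varphi_t(X_0)+|\nabla\varphi(X_0)|\,H(x_0,F(t_0))\le0
\end{equation}
whenever $X_0\in F\cap Q$ and $\varphi$ is a smooth function with $\varphi(X_0)=0$ and $\varphi\ge0$ on $F\cap Q_r(X_0)$ for some $r>0$. The second term is read as zero if $\nabla\varphi(X_0)=0$.

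A {\sl flow} in $Q$ is a pair $(F,F')$ of subsolutions in $Q$ such that $F\cup F'=\R^n\times I$ and the {\sl interface} $\Sigma=F\cap F'$ has Lebesgue measure zero.
\end{defn}

One should think of $F$ and $F'$ as the closures of the moving set and of its complement. The inner and outer level set flows of any initial set give flows in this sense, even if fattening occurs (Appendix I).

\begin{thm}[One-sided $\eps$-regularity]\label{Thm1}
Let $n\ge2$ and $0<s<1$. There exist $\eps_0,r_0>0$, depending only on $n$ and $s$, with the following property. Let $(F,F')$ be a flow in $Q_1$ such that
\[
|F\cap Q_1\cap\{x_n>0\}|\le\eps_0\qquad\mbox{and}\qquad F\cap Q_{\eps_0}\ne\emptyset.
\]
Then $F=\{x_n\le f(x',t)\}$ and $F'=\{x_n\ge f(x',t)\}$ in $Q_{r_0}$, where
\[
\|D^k_{x'}f\|_{L^\infty}+\|\partial_tD^k_{x'}f\|_{L^\infty}\le C(n,s,k)\qquad\mbox{for all }k\ge0.
\]
For almost every $t$, equation \eqref{flow} holds pointwise on the graph of $f(\cdot,t)$.
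\end{thm}

A point of $\Sigma$ is \textit{regular} if, after a rotation of $\R^n$, the flow has this form in a full space-time neighborhood of it. The other points of $\Sigma$ are \textit{singular}. They form a closed set.

\begin{cor}[Density of regular points]\label{Cor1}
Let $(F,F')$ be a flow in $\R^n\times(0,\infty)$ and let $X_0\in\Sigma$. If
\begin{equation}\label{crit}
|F\cap Q_r(X_0)\cap\{(x-x_0)\cdot e>0\}|\le\tfrac12\eps_0\,r^{n+1+s}
\end{equation}
for some unit vector $e$ and some $r<t_0^{1/(1+s)}$, then $X_0$ is regular. Moreover, the regular points are dense in $\Sigma$.
\end{cor}

\subsection{Main results on the singular set.}

We call a continuous function $u$ a \textit{solution} if all the sets $\{u\ge c\}$ and $\{u\le c\}$ are subsolutions. A \textit{flow at level $c$} is a flow with $F\subset\{u\ge c\}$ and $F'\subset\{u\le c\}$. Viscosity solutions of \eqref{levelset} are solutions in this sense. They are Lipschitz in $(x,t)$ if the initial datum is bounded in $C^2(\R^n)$ (Appendix I).

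\begin{thm}[Decay of the gradient at singular points]\label{Thm2}
Let $n\ge2$ and $0<s<1$. There exist $\gamma\in(0,s]$ and $C$, depending only on $n$ and $s$, with the following property. Let $u$ be a solution in $\R^n\times(0,\infty)$ with $|\nabla u|,|u_t|\le L$. Let $X_0$ be a singular point of a flow at some level, and set $r_*=\min\{1,t_0^{1/(1+s)}\}$. Then, for $0<r\le r_*$,
\[
|\nabla u|\le CL\,(r/r_*)^\gamma\qquad\mbox{a.e. in }\{\|X-X_0\|<r\}.
\]
\end{thm}

For all but countably many $c$, the set $\{u=c\}$ has measure zero, and then $(\{u\ge c\},\{u\le c\})$ is a flow. Let $S_c$ be its singular set. Below, dimension means upper Minkowski dimension of compact subsets. The parabolic dimension is defined by coverings with cylinders $Q_r(X)$, so that a smoothly moving hypersurface has parabolic dimension $n+s$.

\begin{thm}[Partial regularity of almost every level set]\label{Thm3}
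Let $u$ be a Lipschitz solution in $\R^n\times(0,\infty)$. Then, for almost every $c$, the set $S_c$ has parabolic dimension at most $n+s-\gamma$, and
\[
\dim S_c(t)\le n-1-\gamma\qquad\mbox{for almost every }t>0.
\]
The last inequality also holds for every $t>0$ and almost every $c$.
\end{thm}

For mean convex sets no genericity is needed.

\begin{thm}[Mean convex sets]\label{Thm4}
Let $E_0$ be a bounded open set with smooth boundary and $H(\cdot,E_0)>0$ on $\partial E_0$. Then the singular set $S$ of its level set flow has parabolic dimension at most $n+s-\gamma$, and $\dim S(t)\le n-1-\gamma$ for almost every $t>0$. If $(x_0,t_0)\in S$ with $t_0>0$, the arrival time $U$ satisfies
\[
|U(x)-U(x_0)|\le C|x-x_0|^{1+\gamma},
\]
where $C$ depends only on $n,s,E_0,t_0$.
\end{thm}

\section{Proof of the density and Harnack estimates}\label{sec.harnack}

Unless otherwise stated, $C$ and $\kappa$ are large and small positive constants that depend only on $n$ and $s$. We use three elementary facts.

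First, polar coordinates show that if $|\nu|\ge1/2$ and $Z\subset\{y:|y\cdot\nu|\le|y|\,w(|y|)\}$, then
\begin{equation}\label{slab}
\int_ZK(y)\,dy\le C\int_0^\infty\min\{1,w(\rho)\}\,\rho^{-1-s}\,d\rho.
\end{equation}

Second, testing \eqref{sub} with $\varphi=t-t_0$ shows that every point of a subsolution is a limit of points of the subsolution at earlier times. Therefore, at the first time at which $F$ meets $\{\varphi\le0\}$, we still have $\varphi\ge0$ on $F$.

Third, a bounded lower (upper) semicontinuous function of time can be approximated in $L^1$ from below (above) by smooth functions. This allows us to build smooth barriers out of volumes of time slices.

The first lemma is a density estimate; see \cite{CRS,Tho} for stationary versions.

\begin{lem}\label{density}
If $F$ is a subsolution in $Q_1$ and $(0,0)\in F$, then $|F\cap Q_1|\ge\kappa$.
\end{lem}

\pf{Lemma \ref{density}}
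If a closed set $A$ is disjoint from $B_\rho(y)$ and $x\in A\cap\partial B_\rho(y)$, then
\begin{equation}\label{ball}
H(x,A)\ge\rho^{-s}\big(1-C_0\,\rho^{-n}|A\cap B_{2\rho}(y)|\big).
\end{equation}
Indeed, we may assume $\rho=1$. Splitting \eqref{H} at distance $r<1$ from $x$ and using \eqref{slab},
\[
H(x,A)\ge-Cr^{1-s}+\kappa r^{-s}-2r^{-n-s}|A\cap B_1(x)|-C,
\]
and it is enough to fix $r$ small.

Let $\eta>0$ be small.  If $|F\cap Q_1|$ is small enough, the weak type estimate for the parabolic maximal function provides $(y,t_1)\notin F$, with $|y|<2^{-7}$ and $2^{-6}<-t_1<2^{-5}$, such that
\[
\big|F\cap Q_1\cap\big(B_{2r}(y)\times(t_1,t_1+r^{1+s})\big)\big|\le\eta\,r^{n+1+s}\qquad\mbox{for all }r>0.
\]
For $0<\tau\le|t_1|$ set $\mu(\tau)=\tau^{-\frac n{1+s}}|F(t_1+\tau)\cap B_{2\tau^{1/(1+s)}}(y)|$. This function is bounded and upper semicontinuous, and it vanishes near $0$. Summing over dyadic intervals gives $\int_0^\tau\mu\le C\eta\tau$. So, for $\eta$ small, there is a smooth $p\ge2^nC_0\mu$ with $\int_0^\tau p\le\tau/4$ for all $\tau$. Define $\rho(\tau)$ by
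\[
\rho^{1+s}=\tau-2\int_0^\tau p\in[\tau/2,\tau].
\]
The closed ball $\overline B_{\rho(\tau)}(y)$ misses $F(t_1+\tau)$ for small $\tau$, and it contains the origin for $\tau=|t_1|$. At the first contact, \eqref{sub} with $\varphi=|x-y|-\rho$ and \eqref{ball} give $\rho'\ge\rho^{-s}(1-p)$. This means $1-2p\ge(1+s)(1-p)$, which is impossible since $p\ge0$ and $0<s<1$.\qed

We now come to the first use of the contact point argument of \cite{BFR}. For the rest of the paper we fix a smooth function $\theta$ with $0\le\theta\le2$, $\theta=0$ in $B_1$, and $\theta=2$ outside $B_2$.

\begin{lem}[Weak Harnack inequality]\label{harnack}
There is $T=T(n,s)\in(0,1)$ with the following property. Let $F$ be a subsolution in $B_3\times(-T,0]$ such that, for all $t\in(-T,0]$,
\[
F(t)\cap B_3\subset\{x_n\le0\}\qquad\mbox{and}\qquad\int_{F(t)\cap\{y_n>0\}}K(y)\,dy\le\eta.
\]
Set $m(t)=|\{y\in B_1:y_n<0\}\setminus F(t)|$. Then every $(x,t)\in F$ with $|x|\le1$ and $t\in(-T,0]$ satisfies
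\[
|x_n|+\eta\ge\kappa\int_{-T}^tm(\tau)\,d\tau.
\]
\end{lem}

\pf{Lemma \ref{harnack}}
Fix such a point $(\bar x,\bar t)$ and let $\beta=\kappa_1\int_{-T}^{\bar t}m$, with $\kappa_1$ small. We may assume $\beta>\eta$. Since $m$ is lower semicontinuous, there is $p\in C_c^\infty((-T,\bar t))$ with $0\le\beta p\le2\kappa_1m$ and $\int p=1$. For a constant $C_1\ge1$ to be chosen, set $T=1/(4C_1)$ and
\[
a(t)=-\frac18+\int_{-T}^t(p-C_1),\qquad\varphi(x,t)=\beta\big(\theta(x)-a(t)\big)-x_n.
\]
Then $a\le1$ and $a(\bar t)\ge1/2$. We claim that $\varphi>0$ on $F\cap(B_3\times(-T,\bar t\,])$. This gives $|\bar x_n|\ge\beta/2$ and proves the lemma.

The claim is clear for $t$ near $-T$ and for $|x|\ge2$. If it fails, there is a first contact point $(x_0,t_0)$ with $|x_0|<2$. Let $\Omega=\{\varphi(\cdot,t_0)\ge0\}$. By \eqref{H},
\[
H(x_0,F(t_0))=H(x_0,\Omega)+2\int_{\Omega\setminus F(t_0)}K(y-x_0)\,dy-2\int_{F(t_0)\setminus\Omega}K(y-x_0)\,dy.
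\]
The first term is $O(\beta)$, by \eqref{slab} with $w(\rho)=C\beta\min\{\rho,1\}$. The second is at least $\kappa\,(m(t_0)-C\beta)$, because $\Omega\supset\{y_n\le-\beta\}$. The last is at most $C\eta\le C\beta$ in absolute value, because $F(t_0)\setminus\Omega\subset\{|y|\ge3,\ y_n>0\}$. Thus $H(x_0,F(t_0))\ge\kappa_0m(t_0)-C_0\beta$, with constants independent of $C_1$ and $\kappa_1$. As $1/2\le|\nabla\varphi|\le2$, inequality \eqref{sub} yields
\[
2\kappa_1m(t_0)-C_1\beta\ge\beta a'(t_0)\ge\tfrac12\kappa_0m(t_0)-2C_0\beta.
\]
This is false if $\kappa_1\le\kappa_0/4$ and $C_1>2C_0$.\qed

\section{Proofs of the regularity results}\label{sec.reg}

We say that a flow is \textit{$h$-flat in $Q_r$ in the direction $e$} if
\[
F\cap Q_r\subset\{x\cdot e\le h\}\qquad\mbox{and}\qquad F'\cap Q_r\subset\{x\cdot e\ge-h\}.
\]
If it is also $\tilde h$-flat there in the direction $\tilde e$, then
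\begin{equation}\label{tilt}
|e-\tilde e|\le4\max\{h,\tilde h\}/r,
\end{equation}
because the point $\frac r2\frac{e-\tilde e}{|e-\tilde e|}$ lies in $F(0)$ or in $F'(0)$. Fix $\alpha=s/2$. Theorem \ref{Thm1} rests on the following improvement of flatness.

\begin{prop}\label{improve}
There is $k_0=k_0(n,s)$ with the following property. Let $(F,F')$ be a flow in $Q_1$ with $(0,0)\in\Sigma$, and let $k\ge k_0$. If the flow is $2^{-j(1+\alpha)}$-flat in $Q_{2^{-j}}$, in some direction $\nu_j$, for $j=0,\dots,k$, then the same is true for $j=k+1$.
\end{prop}

\pf{Proposition \ref{improve}}
Suppose that there are counterexamples along a sequence $k\to\infty$.

\step{1}{Blow-up}
Rotate so that $\nu_k=e_n$, dilate parabolically by $2^k$, and call the result $(F_k,F_k')$. Set $\eps=\eps_k=2^{-k\alpha}$. By \eqref{tilt}, $|\nu_{k-i}-e_n|\le C\eps2^{i\alpha}$. Hence, for $-2^{k(1+s)}<t\le0$,
\begin{equation}\label{growth}
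F_k\subset\{x_n\le C\eps(1+\|X\|)^{1+\alpha}\},\qquad F'_k\subset\{x_n\ge-C\eps(1+\|X\|)^{1+\alpha}\}.
\end{equation}
This holds for all $x\in\R^n$, since it is trivial when $|x|\ge2^k$. We also note that, by \eqref{slab},
\begin{equation}\label{tail}
\int_{\{|y|\ge R,\ |y_n|\le M\eps|y|^{1+\alpha'}\}}K\le C_{\alpha'}M\eps R^{\alpha'-s}\qquad\mbox{for }0<\alpha'<s.
\end{equation}
On each compact subset of $\R^{n-1}\times(-\infty,0]$, and for large $k$, define
\begin{align*}
f_k^+(x',t)&=\eps^{-1}\max\{x_n\in[-1,1]:(x,t)\in F_k\},\\
f_k^-(x',t)&=\eps^{-1}\min\{x_n\in[-1,1]:(x,t)\in F'_k\}.
\end{align*}
Then $f_k^-\le f_k^+$ and $|f_k^\pm|\le C(1+\|(x',t)\|)^{1+\alpha}$. Let $f^+$ be the upper half-relaxed limit of $f_k^+$, and $f^-$ the lower half-relaxed limit of $f_k^-$. We pass to a subsequence along which the hypographs of $f_k^+$ and the epigraphs of $f_k^-$ converge in the sense of Kuratowski. Then $f^\pm$ do not change under further extraction.

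\step{2}{The two limits coincide}
Suppose that $J=f^+(P)-f^-(P)>0$ at $P=(x_0',t_0)$. Choose $A^+>f^+(P)$ and $A^-<f^-(P)$ with $|A^\pm-f^\pm(P)|\le\kappa_2J$, where $\kappa_2$ is small. There is $r_1\in(0,1/2)$ such that $A^-\le f_k^-\le f_k^+\le A^+$ for $|x'-x_0'|,|t-t_0|\le r_1$ and large $k$.

Let $r\ll r_1$ and $t_1=\min\{0,t_0+Tr^{1+s}/4\}$. Since $|F_k\cap F_k'|=0$, one of the two sets misses at least half of
\[
\{|x'-x_0'|<r/2,\ \eps A^-<x_n<\eps A^+\}\times(t_1-Tr^{1+s},\,t_1-Tr^{1+s}/2).
\]
By symmetry, we may assume that this set is $F_k$ along a subsequence. We apply Lemma \ref{harnack} at scale $r$, with center $(x_0',\eps A^+,t_1)$. By \eqref{growth} and \eqref{tail} we can take $\eta=C'\eps r^s$, where $C'$ depends on $P$ and $r_1$, but not on $r$ or $k$. The integral of $m$ over $(-T,-T/2)$ is at least $\kappa\eps J/r$. Scaling back,
\[
f_k^+\le A^+-\kappa J+C'r^{1+s}
\]
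in a neighborhood of $P$, relative to $\{t\le0\}$, that does not depend on $k$. Letting $k\to\infty$ and then $r\to0$, we get $f^+(P)\le f^+(P)+(\kappa_2-\kappa)J$. This is false for $\kappa_2<\kappa$.

Hence $f^+=f^-=:f$ is continuous, and $f_k^\pm\to f$ locally uniformly. Also $f(0,0)=0$, because $(0,0)\in\Sigma$.

\step{3}{The limit equation}
On $\R^{n-1}$ consider
\[
\A\phi(x')=2\,{\rm PV}\int_{\R^{n-1}}\frac{\phi(x')-\phi(y')}{|x'-y'|^{n+s}}\,dy',
\]
a multiple of $(-\Delta)^{\frac{1+s}2}$. Its heat kernel $P_t$ is smooth, and $P_1$ and its derivatives are $O(|x'|^{-n-s})$. Fix $t_1<0$ and let $\tilde f(\cdot,t)=P_{t-t_1}*f(\cdot,t_1)$. We claim that $f=\tilde f$ for $t_1\le t\le0$.

Fix $\alpha'\in(\alpha,s)$ and let $W=(1+|x'|^2)^{(1+\alpha')/2}$, so that $|\A W|\le C_2$. For $\eta>0$, the function $\phi=\tilde f+\eta e^{(C_2+1)(t-t_1)}W$ satisfies $\phi_t+\A\phi\ge\eta$. Suppose that $f-\phi$ is positive somewhere in $\R^{n-1}\times[t_1,0]$. Then its maximum points form a nonempty compact subset of $\{t>t_1\}$.

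Take $R$ large, and let $c_k$ be the maximum of $f_k^+-\phi$ on $\{|x'|\le R\}\times[t_1,0]$. It is attained at points $(x_k',t_k)$ that converge, along a subsequence, to a maximum point $P$ of $f-\phi$. The function $\eps(\phi+c_k)-x_n$ is nonnegative on $F_k\cap(B_R\times[t_1,0])$, and it vanishes at a point $(x_k,t_k)\in F_k$ above $(x'_k,t_k)$. Let $\Omega_k=\{x_n\le\eps(\phi(x',t_k)+c_k)\}$. By \eqref{H} and dominated convergence, $H(x_k,\Omega_k)=\eps\A\phi(P)+o(\eps)$. The set $F_k(t_k)\setminus\Omega_k$ lies in a set of the form \eqref{tail}, with $M$ independent of $R$ and $k$. Hence
\[
H(x_k,F_k(t_k))\ge\eps\A\phi(P)-CM\eps R^{\alpha'-s}-o(\eps).
\]
Dividing \eqref{sub} by $\eps$ and letting $k\to\infty$, we find $\eta\le(\phi_t+\A\phi)(P)\le CMR^{\alpha'-s}$. This fails for large $R$. So $f\le\phi$ for every $\eta$, that is, $f\le\tilde f$. The reverse inequality follows in the same way from $F_k'$.

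\step{4}{Conclusion}
By Step 3 and the growth of $f$, at any fixed point we have $|D^2_{x'}f|\le C|t_1|^{\frac{\alpha-1}{1+s}}$ as $t_1\to-\infty$. So $f$ is affine in $x'$, and then it is constant in $t$. Thus $f=\xi\cdot x'$. It follows that $(F_k,F_k')$ is $o(\eps)$-flat in $Q_{1/2}$, in the direction of $(-\eps\xi,1)$. For large $k$ this is the conclusion of the proposition, a contradiction.\qed

\pf{Theorem \ref{Thm1}}

\step{1}{From one-sided to two-sided flatness}
We show that, given $\sigma\in(0,1)$, there are $r$ and $\eps_0$ such that the flow is $\sigma r$-flat in $Q_r$ in the direction $e_n$.

By Lemma \ref{density}, $F\cap Q_{1/2}\subset\{x_n\le\eps_1\}$, where $\eps_1=C\eps_0^{1/(n+1+s)}\ge\eps_0$. Let $\eps_1\ll\rho\le1/8$. We apply Lemma \ref{harnack} at scale $\rho$, with center $(\eps_1e_n,0)$ and $\eta=C\rho^s$, to a point of $F\cap Q_{\eps_0}$. Since $F'$ agrees with the complement of $F$ up to a null set, we obtain, for $r=T\rho/2$,
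\[
|F'\cap Q_{2r}\cap\{x_n<0\}|\le C(\rho^s+\eps_1/\rho)\,r^{n+1+s}.
\]
If $X\in F'\cap Q_r$ had $x_n<-\sigma r$, then Lemma \ref{density} in $Q_{\sigma r}(X)$ would bound the left-hand side from below by $\kappa(\sigma r)^{n+1+s}$. We exclude this, and ensure that $\eps_1\le\sigma r$, by choosing first $\rho$ and then $\eps_0$ small.

\step{2}{The interface is a $C^{1,\alpha}$ graph}
Let $4\sigma\le2^{-k_0(1+\alpha)}$ and $X\in\Sigma\cap Q_{r/2}$. After rescaling $Q_{r/2}(X)$ to $Q_1$, the hypothesis of Proposition \ref{improve} holds for $k=k_0$, and hence for all $k$. By \eqref{tilt} the directions converge to some $\nu(X)$, and
\begin{equation}\label{camp}
|(y-x)\cdot\nu(X)|\le Cr^{-\alpha}\|Y-X\|^{1+\alpha}\qquad\mbox{for }Y\in\Sigma\cap Q_{r/2}(X).
\end{equation}
Also by \eqref{tilt}, $|\nu(X)-e_n|\le C(2^{-j\alpha}+\sigma2^j)$ for every $j$. So $|\nu(X)-e_n|\le1/10$ if $\sigma$ is small.

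For $|x'|<r/4$ and $-(r/4)^{1+s}<t\le0$, the segment $\{x'\}\times[-2\sigma r,2\sigma r]$ joins $F(t)\setminus F'(t)$ to $F'(t)\setminus F(t)$, so it meets $\Sigma(t)$. Two intersections at distance $\ell\in(0,2\sigma r]$ would give $\ell/2\le C\sigma^\alpha\ell$, by \eqref{camp}. For small $\sigma$ there is therefore exactly one, at a height $f(x',t)$, with $F$ below and $F'$ above. In \eqref{camp} the contribution of $|y_n-x_n|$ to the right-hand side can be absorbed. Thus $f$ is approximated by a time independent affine function, to order $1+\alpha$, in all backward cylinders. This implies that $\nabla f$ is $\alpha$-H\"older continuous with respect to $\|\cdot\|$.

The remaining assertions follow from Proposition \ref{higher}, with $r_0=r/16$.\qed

\pf{Corollary \ref{Cor1}}
Under \eqref{crit}, Theorem \ref{Thm1} applies in $Q_r(x_0,t_0+\tau)$ for all small $\tau>0$. So $X_0$ is regular.

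Now let $X_0\in\Sigma$ be arbitrary. By Lemma \ref{density} for $F'$, and since $|\Sigma|=0$, there are points $(y,t_2)\notin F$ arbitrarily close to $X_0$ with $t_2<t_0$. We choose $X_1\in F$ close to $X_0$, with $t_1>t_2$, such that $\{y\}\times[t_2,t_1]$ misses $F$. If $X_1=X_0$ does not work, let $t_3$ be the first time after $t_2$ with $(y,t_3)\in F$, and take $X_1\in F$ near $(y,t_3)$ at an earlier time.

The quotient $|x-y|/(t-t_2)$ has a positive minimum $\lambda$ on $F\cap\{t_2<t\le t_1\}$. It is attained at a point $\bar X\in\Sigma$ with $|\bar x-y|\le|x_1-y|$. Near $\bar X$, and for $t\le\bar t$, the set $F$ avoids the smooth region $\{|x-y|<\lambda(t-t_2)\}$. Hence \eqref{crit} holds at $\bar X$ for small $r$, and $\bar X$ is a regular point close to $X_0$.\qed

\section{Proofs of the results on the singular set}\label{sec.sing}

We now compare two nearby level sets. At a pair of closest points, one would translate the first set until it touches the second. To localize this argument, the length of the translation has to vary. A general deformation would change the curvature by a singular integral that we cannot control. We therefore choose one that is conformal to first order at the contact point.

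\begin{lem}\label{contact}
Let $\beta>0$ be small, $d\in(0,1)$, and $|e|=1$. Let $A,A'\subset\R^n$ be disjoint closed sets with $0\in A$ and $de\in A'$. Assume that
\[
\dist(z,A')\ge d\,g(z)\qquad\mbox{for all }z\in A\cap B_{1/\beta},
\]
where $g$ is smooth, $g(0)=1$, and $\|g-1\|_{C^2(\R^n)}\le\beta$. Assume also that $H(0,A)\le1$, and set $\lambda=1-sd\,\nabla g(0)\cdot e$. Then, for $\zeta\in C_c^\infty(B_4)$ with $0\le\zeta\le1$,
\[
\lambda H(0,A)+H(de,A')\ge\kappa\left[\int_{(A\cup A')^c}\zeta-d\Big|\int_A\nabla\zeta\Big|\right]_+-C(\beta d+d^{2-s}),
\]
where $C$ also depends on $\|\zeta\|_{C^2}$.
\end{lem}

\pf{Lemma \ref{contact}}

\step{1}{Tangent half-spaces}
Let $q=\nabla g(0)$. Squaring $|z-de|\ge d\,g(z)$ gives $z\cdot(e+dq)\le C|z|^2/d$ on $A\cap B_1$. So $A$ is touched from outside at $0$, with tangent half-space $\Pi=\{z\cdot(e+dq)\le0\}$. By \eqref{H} and \eqref{slab},
\begin{equation}\label{abs}
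\int|\chi_A-\chi_\Pi|\,K=\frac12H(0,A)+2\int_{A\setminus\Pi}K\le Cd^{-s}.
\end{equation}
The set $A'$ is touched at $de$ by $B_d$. Its tangent half-space is the complement of $\Pi'=\{(y-de)\cdot e\le0\}$.

\step{2}{The deformation}
Let $\chi\in C_c^\infty(B_1)$, with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$. Define
\[
N(z)=e+\chi(z)\big((q\cdot e)z-(e\cdot z)q\big),\qquad Z(z)=\chi(\beta z)\Big(1-\frac{\beta|z|^2}{1+|z|^2}\Big)\,g(z)\,\frac{N(z)}{|N(z)|}.
\]
Then $Z(0)=e$ and $|DZ|+|D^2Z|\le C\beta$. Since $N-e$ is orthogonal to $e$,
\[
DZ(0)z=(q\cdot e)z+(q\cdot z)e-(e\cdot z)q.
\]
In particular, the symmetric part of $DZ(0)$ is $(q\cdot e)\,{\rm Id}$, and $e\cdot DZ(0)z=q\cdot z$.

The map $\Phi(z)=z+dZ(z)$ is a diffeomorphism with $\Phi(0)=de$. We have $|Z|<g$ away from the origin and $Z=0$ outside $B_{1/\beta}$. Hence $\Phi(A)\cap A'=\{de\}$. Write $\mathcal R$ for any quantity bounded by $C\beta d\min\{|z|,1\}+Cd^2$. Then
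\[
|\Phi(z)-de|^2=|z|^2(1+2d\,q\cdot e+\mathcal R),\qquad\det D\Phi(z)=1+nd\,q\cdot e+\mathcal R,
\]
and therefore
\begin{equation}\label{kernel}
K(\Phi(z)-de)\det D\Phi(z)=(\lambda+\mathcal R)\,K(z).
\end{equation}
Moreover, $|(\Phi(z)-de)\cdot e-z\cdot(e+dq)|\le C\beta d\min\{|z|^2,|z|\}$. By \eqref{slab}, the integral of $K$ over the symmetric difference of $\Phi^{-1}(\Pi')$ and $\Pi$ is at most $C\beta d$.

\step{3}{The mass of the gap}
Let $\Gamma=(\Phi(A)\cup A')^c$. By \eqref{H},
\[
H(de,A')=2\int_\Gamma K(y-de)\,dy+2\int(\chi_{\Phi(A)}-\chi_{\Pi'})(y)\,K(y-de)\,dy.
\]
In the last term we substitute $y=\Phi(z)$ and use Step 2 and \eqref{abs}. The function $\min\{|z|,1\}K(z)$ is integrable because $s<1$, so this term equals $-\lambda H(0,A)+O(\beta d+d^{2-s})$. The first term is at least $\kappa\int_\Gamma\zeta\ge0$. Finally,
\[
\int_\Gamma\zeta=\int_{(A\cup A')^c}\zeta-d\int_A{\rm div}(\zeta Z)+O(d^2)\ge\int_{(A\cup A')^c}\zeta-d\Big|\int_A\nabla\zeta\Big|-C(\beta d+d^2),
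\]
since $|Z-e|+|DZ|\le C\beta$ in $B_4$.\qed

The next proposition is the heart of the paper.

\begin{prop}\label{decay}
The following holds for all sufficiently small $\beta>0$, depending only on $n$ and $s$. Let $u$ be a solution in $\R^n\times(-2,2)$, with $|u_t|\le\beta$ everywhere and $|\nabla u|\le1$ in $B_{2/\beta}\times(-2,2)$. If the origin is a singular point of a flow $(F,F')$ at level $u(0,0)$, then
\[
|\nabla u|\le1-\beta/8\qquad\mbox{a.e. in }B_\beta\times(-\beta,\beta).
\]
\end{prop}

\pf{Proposition \ref{decay}}
Suppose that the conclusion fails for some small $\beta$.

\step{1}{Two level sets and their excess}
Near a point of differentiability where $|\nabla u|>1-\beta/8$, we find $X_1=(x_1,t_1)$ and $Y_1=(y_1,t_1)$ in $B_\beta\times(-\beta,\beta)$ such that
\[
\delta:=u(X_1)-u(Y_1)>0,\qquad|x_1-y_1|<(1+\beta/4)\,\delta,\qquad\delta^{1-s}\le\beta^2.
\]
Set $c=u(Y_1)$ and
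\[
G=\{u\ge c+\delta\},\qquad G'=\{u\le c\},\qquad D=\{c+\beta\delta<u<c+\delta\}.
\]
Let $v$ be the truncation to $[0,1]$ of $(u-c-\beta\delta)/((1-\beta)\delta)$. Fix a smooth $\zeta_0$ with $0<\zeta_0\le1$ in $B_1$ and $\zeta_0=0$ elsewhere, and let $\zeta=\zeta_0^2$. Define
\[
b(t)=\frac1\delta\int_{D(t)}\zeta\,dx,\qquad\E(t)=(1-\beta)\,b(t)-\Big|\int v(x,t)\nabla\zeta\,dx\Big|.
\]
The function $\E$ is lower semicontinuous, and $\delta\E\le|B_1|$.

\noindent\textsl{Claim. }There are $T_1\in(0,1/2)$ and $\kappa_3>0$, depending only on $n$ and $s$, such that
\begin{equation}\label{excess}
\int_{-T_1}^{-\beta}\E_+\,dt\le\beta/\kappa_3.
\end{equation}

\step{2}{A barrier for the distance}
Suppose that \eqref{excess} fails. Then there is $p\in C_c^\infty((-T_1,-\beta))$ with $0\le\beta p\le\kappa_3\E_+$ and $\int p=1$. For a constant $C_1\ge1$ to be chosen, let $T_1=1/(8C_1)$, assume $\beta<T_1$, and set
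\[
a(t)=-\frac18+\int_{-T_1}^t(p-C_1),\qquad\psi(x,t)=1+\beta\big(a(t)-\theta(x)\big).
\]
Then $a\le1$ on $[-T_1,\beta]$, and $a\ge1/2$ on $[-\beta,\beta]$. With $|X-Y|$ the Euclidean distance in $\R^{n+1}$, we minimize
\[
|X-Y|-\delta\psi(X)\quad\mbox{over}\quad X\in G\cap(\overline B_{3+1/\beta}\times[-T_1,\beta]),\quad Y\in G'\cap\{|t|\le1\}.
\]
The minimum is negative, as the pair $(X_1,Y_1)$ shows. Let it be attained at $X_0=(x_0,t_0)$ and $Y_0=(x_0+de,t_0+\tau)$, with $|e|=1$ and $d\ge0$, and put $\ell=|X_0-Y_0|$. We have $\ell<\delta\psi(X_0)\le(1+\beta)\delta$. On the other hand,
\[
\delta\le u(X_0)-u(Y_0)\le d+\beta|\tau|\le(1+\beta^2)^{1/2}\ell.
\]
It follows that $a(t_0)-\theta(x_0)>-\beta/2$, so $|x_0|<2$ and $t_0>-T_1$. It also follows that
\begin{equation}\label{sizes}
(1-2\beta)\delta\le d\le\ell\le(1+\beta)\delta,\qquad\tau^2\le6\beta\delta^2.
\end{equation}

Let $A=G(t_0)-x_0$ and $A'=G'(t_0+\tau)-x_0$. We test $G$ at $X_0$ with $|X-Y_0|-\delta\psi(X)$, and $G'$ at $Y_0$ with $|X_0-Y|$, in each case minus a constant. This gives
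\begin{equation}\label{two}
\Big|e+\frac{\ell\delta}d\nabla\psi(X_0)\Big|\,H(0,A)\le\frac\tau d+\frac\ell d\,\delta\beta\,a'(t_0),\qquad H(de,A')\le-\frac\tau d.
\end{equation}

\step{3}{Proof of the Claim}
We check the hypotheses of Lemma \ref{contact}. Since $\delta\beta a'\le\kappa_3|B_1|$, \eqref{sizes} and \eqref{two} give $H(0,A)\le1$ if $\kappa_3$ and $\beta$ are small. Since $|u(\cdot,t_0+\tau)-u(\cdot,t_0)|\le\beta\delta$, the sets $A$ and $A'$ are disjoint, and both miss $D(t_0)-x_0$. By minimality, $\dist(z,A')\ge d\,g(z)$ on $A\cap B_{1/\beta}$, where
\[
g(z)=\frac1d\Big[\big(\ell-\delta\beta\,(\theta(x_0+z)-\theta(x_0))\big)^2-\tau^2\Big]^{1/2}.
\]
Here $g(0)=1$, and $\|g-1\|_{C^2}\le C\beta$ by \eqref{sizes}. So the lemma applies, with $C\beta$ in place of $\beta$ and with the weight $\zeta(x_0+\cdot)$.

The function $v-\chi_G$ vanishes outside $D$, and
\[
\int_{D(t_0)}|\nabla\zeta|\le C\int_{D(t_0)}\zeta^{1/2}\le C(\delta\,b(t_0))^{1/2}\le\frac\beta2\,b(t_0)+\frac{C\delta}\beta.
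\]
Together with \eqref{sizes} and $\delta^{1-s}\le\beta^2$, the lemma then gives the lower bound
\[
\lambda H(0,A)+H(de,A')\ge\kappa\delta\,\E_+(t_0)-C\beta\delta.
\]
Both $\lambda$ and the coefficient of $H(0,A)$ in \eqref{two} are $1+O(\beta\delta)$. So \eqref{two} gives the upper bound
\[
\lambda H(0,A)+H(de,A')\le C\beta\delta+\beta\delta\big(2p(t_0)-C_1/2\big).
\]
Therefore $\kappa\E_+(t_0)\le2\kappa_3\E_+(t_0)+(C-C_1/2)\beta$, with $\kappa$ and $C$ independent of $\kappa_3$ and $C_1$. This is false if $\kappa_3\le\kappa/2$ and $C_1>2C$. The Claim is proved.

\step{4}{Small excess implies regularity}
If the proposition is false, we have \eqref{excess} along a sequence of counterexamples with $\beta\to0$. We omit the index. Almost everywhere in $B_1\times(-T_1,0)$,
\[
|\nabla v|\le\frac{\chi_D}{(1-\beta)\delta},\qquad|v_t|\le\frac{\beta\,\chi_D}{(1-\beta)\delta}.
\]
As $|\int v\nabla\zeta|\le C$, \eqref{excess} shows that $\int b\,dt\le C$. Here and below, time integrals are taken over $(-T_1,-\beta)$. Hence
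\[
\iint\zeta|\nabla v|\le C,\qquad\iint\zeta|v_t|\le C\beta,\qquad\iint_D\zeta\le C\delta.
\]
By compactness in $BV$, along a subsequence $v\to\chi_E$ and $\chi_D\to0$ in $L^1(B_1\times(-T_1,0))$, for a set $E\subset B_1$ that does not depend on $t$. Moreover,
\[
(1-\beta)^2\int\zeta|\nabla v|\,dx\le\E(t)+\Big|\int v\nabla\zeta\,dx\Big|\qquad\mbox{for a.e. }t.
\]
Integrating in time and passing to the limit, we get $\int\zeta\,d|D\chi_E|\le|\int\zeta\,dD\chi_E|$. So $D\chi_E$ has a constant direction in $B_1$. Thus $E=B_1\cap\{x\cdot\bar e<h\}$ for some unit vector $\bar e$ and some $h\in[-1,1]$.

The subsolutions $G\subset\{v=1\}$ and $G'\subset\{v=0\}$ contain the points $X_1$ and $Y_1$, which tend to the origin. By Lemma \ref{density}, both $E$ and its complement have positive measure in every ball $B_r$. Hence $h=0$.

If $u(0,0)\ge c+\delta$, then $F\subset\{v=1\}$, and $|F\cap Q_{T_1}\cap\{x\cdot\bar e>0\}|$ is small. Otherwise $F'\subset\{v=0\}\cup D$, and $|F'\cap Q_{T_1}\cap\{x\cdot\bar e<0\}|$ is small. In either case \eqref{crit} eventually holds at the origin, for $(F,F')$ or for $(F',F)$. As in Corollary \ref{Cor1}, the origin is regular, a contradiction.\qed

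\pf{Theorem \ref{Thm2}}
Fix $\beta$ as in Proposition \ref{decay}, so small that $\vartheta=\beta^2/2$ satisfies $\vartheta^s\le1-\beta/8$. Define $\gamma\in(0,s]$ by $\vartheta^\gamma=1-\beta/8$, and set
\[
\rho_j=\beta^{1/s}r_*\vartheta^j,\qquad L_j=L\vartheta^{j\gamma}.
\]
It suffices to show that $|\nabla u|\le L_j$ in $\{\|X-X_0\|<\rho_j\}$ for all $j$. This is clear for $j=0$. Assume it for $j$, let $r=\beta\rho_j/2$, and consider
\[
\tilde u(x,t)=\frac{u(x_0+rx,\,t_0+r^{1+s}t)}{L_jr}.
\]
Then $|\nabla\tilde u|\le1$ in $B_{2/\beta}\times(-2,2)$, and $|\tilde u_t|\le Lr^s/L_j\le\beta\vartheta^{j(s-\gamma)}\le\beta$. Since $\beta r=\rho_{j+1}$, Proposition \ref{decay} gives the bound for $j+1$.\qed

\pf{Theorem \ref{Thm3}}
Cover a compact subset of $\R^n\times(0,\infty)$ by a grid of boxes of side $r=2^{-k}$ in space and $r^{1+s}$ in time. There are at most $Cr^{-n-1-s}$ boxes, and at most $Cr^{-n}$ of them meet a given time slice. In this proof the constants depend on $u$ and on the compact set.

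Call a box \textit{bad} if it meets $S_c$ for some $c$. By Theorem \ref{Thm2} and the bound on $u_t$, the image of a bad box under $u$ is an interval of length at most $Cr^{1+\gamma}$. Let $N_k(c)$ be the number of bad boxes whose image contains $c$, and let $N_k(c,t)$ be the number of those that meet the slice at time $t$. These boxes cover $S_c$ and $S_c(t)$, respectively, within the compact set. We have
\[
\int_\R N_k(c)\,dc\le Cr^{-(n+s-\gamma)},\qquad\int_\R N_k(c,t)\,dc\le Cr^{-(n-1-\gamma)}.
\]
Hence $\sum_kk^{-2}2^{-k(n+s-\gamma)}N_k(c)$ is finite for almost every $c$. Likewise, for every $t$, the sum $\sum_kk^{-2}2^{-k(n-1-\gamma)}N_k(c,t)$ is finite for almost every $c$. We conclude by Fubini's theorem and an exhaustion by compact sets.\qed

\pf{Theorem \ref{Thm4}}
By Lemma \ref{arrival}, $u=(U(x)-t)_+$ is a Lipschitz solution. For $c>0$, its flow at level $c$ is the flow of $E_0$ shifted in time by $c$. Thus $S_c(t)=S(t+c)$. The bound on the parabolic dimension follows from Theorem \ref{Thm3} by taking arbitrarily small admissible $c$. The bound for almost every time follows from the last assertion of that theorem, with $t$ arbitrarily small. The estimate for $U$ is Theorem \ref{Thm2} at the point $(x_0,t_0/2)$ and the level $t_0/2$.\qed

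\section{Scope of the results and the classical case}\label{sec.comments}

\subsection{Exponents and exceptional levels}

For a ball of radius $R$, the arrival time is a multiple of $R^{1+s}-|x|^{1+s}$. So the exponent in Theorem \ref{Thm2} cannot exceed $s$. Our $\gamma$ comes from a compactness argument, and we do not claim that it is optimal. For the exceptional levels in Theorem \ref{Thm3} we prove only Theorem \ref{Thm2} and the density of regular points. We do not know whether their singular sets are $\mathcal H^{n-1}$-negligible.

\subsection{The classical case $s=1$}

Theorem \ref{Thm1} is false for the classical flow. A thin slab $F=\{-\eps\le x_n\le0\}$ is stationary and satisfies both hypotheses, but it is not a subgraph. When $s<1$, the upper face of the slab feels the mass missing below the lower face, and Lemma \ref{harnack} forces it to move. Accordingly, our constants degenerate as $s\to1$.

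\section{Appendix I. Level set solutions and their basic properties}

For a bounded and uniformly continuous datum $u_0$, equation \eqref{levelset} has a unique bounded viscosity solution, and the comparison principle holds \cite{Imb}; see also \cite{CMP}. The notion of solution is invariant under $u\mapsto-u$ and under nondecreasing relabelings, and subsolutions are stable under upper half-relaxed limits. Consequently, the indicator functions of
\[
\{u\ge c\},\qquad\{u\le c\},\qquad\overline{\{u>c\}},\qquad\overline{\{u<c\}}
\]
are viscosity subsolutions, the closures being taken in space-time. Testing them with $1+\varphi$ gives \eqref{sub}. We use here two standard equivalences: the curvature may be evaluated on the set itself instead of on the test function, and it is enough to touch for $t\le t_0$.

The sets $E^-(t)=\{u(\cdot,t)>0\}$ and $E^+(t)=\{u(\cdot,t)\ge0\}$ depend only on $\{u_0>0\}$ and $\{u_0\ge0\}$. They are the inner and outer flows.

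\begin{lem}
For every $c$, the pairs $(\overline{\{u>c\}},\{u\le c\})$ and $(\{u\ge c\},\overline{\{u<c\}})$ are flows at level $c$. If $u_0$ is bounded in $C^2(\R^n)$, then $u$ is Lipschitz.
\end{lem}

\noindent\textsl{Proof. }We must show that the interface $\partial\{u>c\}\subset\{u=c\}$ is a null set; the other pair is symmetric. Apply Lemma \ref{density} to the sets $\{u\ge c'\}$ with $c'>c$. By approximation,
\[
|\{u>c\}\cap Q_r(X)|\ge\kappa r^{n+1+s}
\]
for every $X\in\overline{\{u>c\}}$ and small $r$. So no point of the interface is a parabolic density point of $\{u=c\}$, and the interface is null.

If $u_0$ is bounded in $C^2$, then \eqref{slab} gives
\[
|\nabla u_0(x)|\,\big|H(x,\{u_0\ge u_0(x)\})\big|\le C|\nabla u_0(x)|^{1-s}\|D^2u_0\|_\infty^s.
\]
Thus $u_0\pm Mt$ are a super- and a subsolution for large $M$. Comparison and translation invariance give the Lipschitz bounds in $x$ and $t$.\qed

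The next fact is well known, compare \cite{CN2}.

\begin{lem}\label{arrival}
Let $E_0$ be as in Theorem \ref{Thm4}. Let $U(x)=\sup\{t:x\in E^+(t)\}$ on $\overline{E_0}$, and $U=0$ elsewhere. Then $U$ is Lipschitz, $E^+(t)=\{U\ge t\}$ and $E^-(t)=\{U>t\}$ for $t>0$, and $(U(x)-t)_+$ is a solution.
\end{lem}

\noindent\textsl{Proof. }For small $\lambda,h_0>0$, the smooth sets $\{\dist(\cdot,E_0^c)\ge\lambda h\}$, $0<h\le h_0$, move inwards more slowly than their curvature prescribes. So they contain $E^+(h)$. Comparing with translates, we get $E^+(t+h)+B_{\lambda h}\subset E^-(t)$ for all $t\ge0$ and $0<h\le h_0$. This gives the first assertions, with Lipschitz constant $1/\lambda$. Each closed super- or sublevel set of $(U-t)_+$ is either trivial, or a time translate of $E^+$ or of the complement of $E^-$. Hence it is a subsolution.\qed

\section{Appendix II. Higher regularity of the graph}

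In this appendix $x,z\in\R^{n-1}$, and $\mathcal C^\beta$ stands for $L^\infty_tC^\beta_x$. We consider operators
\begin{equation}\label{LA}
\A w(x,t)=\int_{\R^{n-1}}\big(2w(x,t)-w(x+z,t)-w(x-z,t)\big)\frac{A(x,z,t)}{|z|^{n+s}}\,dz,
\end{equation}
which have order $1+s$. We need the following special case of a theorem of Mikulevi\v cius and Pragarauskas.

\begin{thm}[\cite{MP}]\label{MP}
Let $\beta\in(0,1)$ with $\beta+s\ne1$. Let $A$ be measurable, even in $z$, bounded between two positive constants, and bounded in $C^\beta_x$ uniformly in $(z,t)$. Then, on a bounded time interval and for every $h\in\mathcal C^\beta$, the equation $W_t+\A W=h$ with zero initial datum has a unique solution $W\in\mathcal C^{1+s+\beta}$ that is Lipschitz in $t$. Its norm is bounded by a constant times the norm of $h$.
\end{thm}

By taking difference quotients in $x$, the statement extends to all $\beta>0$ such that $\beta$ and $\beta+s$ are not integers. The bootstrap below is a parabolic version of the one in \cite{BFV}.

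\begin{prop}\label{higher}
Let $f$ and $r$ be as in Step 2 of the proof of Theorem \ref{Thm1}. Then the conclusions of that theorem hold with $r_0=r/16$.
\end{prop}

\noindent\textsl{Proof. }We know that $f\in\mathcal C^{1+\alpha}$ and that $\nabla f$ is continuous. Let $f\in\mathcal C^{1+\beta}$ in a cylinder of radius at most $r/8$, where $\beta$ and $\beta+s$ are not integers. We show that $f\in\mathcal C^{1+s+\beta}$ in any smaller concentric cylinder, with estimates.

Let $\bar f\in\mathcal C^{1+\beta}$ be the product of $f$ with a spatial cutoff. Let $\chi(x,t)\ge0$ be a smooth cutoff that vanishes near the initial time and is supported in the interior of $\{\bar f=f\}$. Write $\delta_zw=w(x+z)-w(x)$, and let $\A$ be given by \eqref{LA} with
\[
A=\sqrt{1+|\nabla\bar f|^2}\int_0^1\Big(1+\frac{(\lambda\,\delta_z\bar f-(1-\lambda)\,\delta_{-z}\bar f)^2}{|z|^2}\Big)^{-\frac{n+s}2}d\lambda.
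\]
The quotients $\delta_{\pm z}\bar f/|z|$ are averages of derivatives of $\bar f$, so $A$ satisfies the hypotheses of Theorem \ref{MP}. Integrating \eqref{H} in the vertical variable and symmetrizing in $z$, we find that at a point of the support of $\chi$ where $f$ is touched from above,
\[
\sqrt{1+|\nabla f|^2}\;H\big((x,f),F(t)\big)=\A\bar f+g,
\]
where
\[
g(x,t)=2\sqrt{1+|\nabla f|^2}\int_{\R^n}\big(\chi_{\{y_n\le\bar f(y',t)\}}-\chi_{F(t)}\big)\,K\big(y-(x,f)\big)\,dy.
\]
The last integrand vanishes near $(x,f)$. So $\chi g\in\mathcal C^\beta$, and $\chi g$ is lower semicontinuous because $F$ is closed.

By \eqref{sub} and the product rule, $w=\chi\bar f$ is a viscosity subsolution of $w_t+\A w=h$, where
\[
h=\chi_t\bar f+\bar f\A\chi-2\int\delta_z\chi\,\delta_z\bar f\,\frac{A\,dz}{|z|^{n+s}}-\chi g\in\mathcal C^\beta.
\]
At the zeros of $\chi$ this equation holds pointwise, since $\chi$ vanishes there to second order. Using $F'$, we see that $w$ is a supersolution of the same equation with a lower semicontinuous right-hand side. This right-hand side equals $h$ whenever $|\Sigma(t)|=0$, hence for almost every $t$.

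Let $W$ be given by Theorem \ref{MP}, extended by zero to earlier times, and let $W_j$ be smooth mollifications of $W$ in space and backwards in time. We claim that $w=W$. Fix $\eta>0$, and let $B$ be a closed ball outside which $\eta|x|>\|w\|_\infty+\|W\|_\infty$. The functions
\[
t\mapsto\max_{x\in B}\big(h-\partial_tW_j-\A W_j\big)_+
\]
are upper semicontinuous and tend to zero in $L^1$. Let $e_j$ be smooth majorants of them that also tend to zero in $L^1$. Call the initial time $t_1$ and take $M>\|\A\sqrt{1+|x|^2}\|_\infty$. The subsolution property shows that
\[
w-W_j-\int_{t_1}^te_j-\eta\big(\sqrt{1+|x|^2}+M(t-t_1)\big)
\]
cannot have a positive maximum. Letting $j\to\infty$ and then $\eta\to0$, we get $w\le W$. In the same way, $w\ge W$.

Thus $f\in\mathcal C^{1+s+\beta}$ where $\chi=1$. Moreover, $f$ is Lipschitz in $t$ there, and the equation holds pointwise for almost every $t$. Iterating, we bound all the spatial derivatives of $f$. Differentiating $w_t=h-\A w$ in $x$ then bounds their time derivatives.\qed

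\end{document}
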